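# Limits of general patchworking

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every sufficiently large degree there is a smooth real plane curve which is not rigidly isotopic to any curve obtained by Viro's patchworking, whatever the pieces, unless one piece fills the Newton triangle up to a margin of width three. This follows from the existence of *bounded* rigid isotopy classes. Up to projective transformations, all curves in the classes constructed here lie very close to a single line arrangement, and all their semistable degenerations have only simple singularities.

## 1. Introduction

The first part of Hilbert's 16th problem asks for the classification of smooth real plane curves of degree $d$. One may classify their *real schemes*, that is, their ambient isotopy types in $\mathbb{RP}^2$. Following Rokhlin [18], one may also classify them up to *rigid isotopy*, that is, up to deformation through smooth curves of degree $d$. The first classification is known for $d\le7$ [20], and the second for $d\le6$ [16].

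The main source of examples is Viro's patchworking [20, 21], which glues a curve from pieces indexed by the cells of a regular subdivision of the triangle $d\cdot\Delta_2$. The limits of its combinatorial version, whose results are called T-curves, have been studied in detail. Itenberg [11] showed that T-curves miss some real schemes in large degree. Answering a question of Itenberg and Viro [12], Geiselmann et al. [6] showed that this first happens in degree eight. The maximal T-curves of degrees eight and nine have since been enumerated [7]. Demory [4] proved that non-unimodular triangulations give no further maximal schemes in even degree.

All these results restrict the pieces, and some of the curves missed in [6] were constructed by Viro with larger pieces. This leaves the question whether the general method reaches every curve. We answer it in the negative for rigid isotopy.

> *In every large degree, some rigid isotopy class contains no patchwork, apart from those in which one cell fills the triangle up to a margin of width three.* (Corollary 17)

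The subdivision, the pieces and the coordinates are arbitrary here. Some margin has to be allowed; see Remark 3. The obstruction is that the class has no deep degenerations at all.

> *In every large degree, some rigid isotopy class is, modulo projective transformations, relatively compact among the curves with simple singularities.* (Theorem 16)

We are not aware of an earlier example of either kind. Our results concern rigid isotopy classes, and they do not decide the corresponding question for real schemes. We make no attempt to compute the degree threshold.

The curves are smoothings of a line arrangement with many triple points. At each triple point we require a small oval, and at each node we prescribe the smoothing. To first order these conditions become linear inequalities. We choose them so that they cut out a tiny nonempty polytope, from which a rigid isotopy cannot escape.

Several ingredients have precedents. Simple singularities of a plane curve cannot always be perturbed independently; see Degtyarev's survey [3]. The interplay between smoothed nodes and triple points also appears in work of Orevkov [17]. Confinement by a stress with prescribed signs is the principle behind tensegrity frameworks [19]. Incidences were used to encode arithmetic, and to force tiny quantities, by Mnëv [14] and by Goodman, Pollack and Sturmfels [8]. Our incidences come from the group law of a cubic, as in the classical orchard configurations; see [9]. The new task is to confine a *smooth* curve, all of whose coefficients may move.

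**Outline.** Section 2 shows that bounded classes obstruct patchworking. Section 3 constructs the line arrangement, and Section 4 proves its infinitesimal rigidity. Section 5 finds a suitable stress. Section 6 smooths the arrangement and proves the main results. Section 7 concludes with open questions.

## 2. Viro's patchworking

A real curve is *smooth* if its complexification is nonsingular. The rigid isotopy classes are the connected components of the space of smooth real curves of degree $d$. Each is invariant under the connected group $G=\mathrm{PGL}_3(\mathbb R)$. Throughout, $d\ge10$.

### 2.1. Bounded classes

We call a rigid isotopy class *bounded* if it is contained in $G\cdot\mathcal K$, where $\mathcal K$ is a compact set of real curves with only simple singularities. Such curves are reduced, and their points have multiplicity at most three.

We use the following facts from geometric invariant theory [15].

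- A curve whose points all have multiplicity less than $d/3$ is stable, by the Hilbert–Mumford criterion.
- The group $\mathrm{PGL}_3(\mathbb C)$ acts properly on the stable curves.
- The semistable curves have a projective quotient, and the fiber of the quotient map through a stable curve is its orbit.

**Lemma 1.** *Let $\mathcal R\subset G\cdot\mathcal K$ be a bounded class. Every semistable curve in the closure of $\mathcal R$ is projectively equivalent over $\mathbb C$ to a curve in $\mathcal K$.*

*Proof.* The image of $\mathcal K$ in the quotient is compact and contains the image of $\mathcal R$. Hence it contains the image of every semistable limit. All curves in $\mathcal K$ are stable. ∎

### 2.2. General patchworking

Let $\Delta_2=\operatorname{conv}\{(0,0),(1,0),(0,1)\}$. Consider a subdivision of $d\cdot\Delta_2$ into lattice polygons, induced by a convex piecewise linear function $\nu$. Let $f=\sum f_{ij}x^iy^j$ be a real polynomial such that, for each cell $P$, the truncation $f^P$ has Newton polygon $P$ and is nondegenerate. The latter means that the truncations of $f$ to $P$ and to its edges define nonsingular curves in $(\mathbb C^*)^2$.

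The corresponding *patchwork* is the curve of degree $d$ defined by
$$f_t=\sum f_{ij}\,t^{\nu(i,j)}x^iy^j$$
for small $t>0$; see [21].

**Proposition 2.** *If a patchwork lies in a bounded class, then one of its cells contains the triangle $\operatorname{conv}\{(3,3),(d-6,3),(3,d-6)\}$.*

*Proof.* We use homogeneous exponents $v=(v_0,v_1,v_2)$ with sum $d$. Let $P$ be a two-dimensional cell containing the barycenter $(d/3,d/3,d/3)$. Let $C$ be the curve obtained by homogenizing $f^P$ to degree $d$. After positive rescalings of the coordinates, the patchworked curves converge to $C$. So $C$ lies in the closure of the class.

We claim that the pair $(\mathbb P^2,\frac3dC)$ is log canonical. By nondegeneracy, a smooth toric surface dominating both $\mathbb P^2$ and the toric surface of $P$ is a log resolution. A toric divisor on it corresponds to a primitive vector $w\in\mathbb Z^3_{\ge0}$ with $\min w_i=0$. Its log discrepancy is
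$$w_0+w_1+w_2-\tfrac3d\min_{v\in P}\langle w,v\rangle ,$$
which is nonnegative because $P$ contains the barycenter. The remaining components have coefficient $3/d\le1$. This proves the claim.

A plane curve of degree $d$ with $(\mathbb P^2,\frac3dC)$ log canonical is semistable [10, §10]. By Lemma 1, the curve $C$ has multiplicity at most three at each coordinate point. Thus, for each $i$, the cell $P$ contains a point with $v_i\ge d-3$. The triangle spanned by these three points has its sides in the strips $\{v_i\le3\}$ and surrounds the barycenter. So it contains $\{v_0,v_1,v_2\ge3\}$. ∎

**Remark 3.** Every smooth curve with a real point is rigidly isotopic to a patchwork with two cells. Choose generic coordinates with the origin on the curve, and cut off the unit triangle at the corresponding corner. So the margin in Proposition 2 cannot be dropped.

## 3. A line arrangement

We fix a large constant $K$ and let $m\to\infty$. The degree $d$ will be of order $m$, and $\eta$ will be a number in $[m^{-K},2m^{-K}]$.

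We write $X\lesssim Y$, or $X=O_*(Y)$, if $|X|\le m^CY$ for all large $m$, where $C$ depends neither on $m$ nor on $K$. Likewise, *bounded* quantities are bounded independently of $m$ and $K$. Only finitely many exponents $C$ occur, and $K$ is taken large compared with all of them. In particular, a quantity $\lesssim\eta^{1/3}$ is negligible compared with a quantity $\gtrsim1$.

### 3.1. Residues

The first step is a rigid system of linear relations in $\mathbb R/\mathbb Z$ in which one further relation almost holds. The decay argument in the proof is familiar from homoclinic points of toral automorphisms [13]. Put $n=\lfloor m/2\rfloor$.

**Lemma 4.** *For large $m$ there are $\gamma_i\in\mathbb R/\mathbb Z$, for $i\in\mathbb Z/m$, and $\eta\in[m^{-K},2m^{-K}]$ with the following properties.*

1. *We have $\gamma_i+\gamma_{i+1}+\gamma_{i+3}=0$ for all $i$, and $\gamma_0+\gamma_n=\eta$.*
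2. *Consider a difference $\gamma_i-\gamma_k$ with $i\ne k$, or a sum of one, two or three of the $\gamma_i$, with repetitions allowed, other than $\gamma_0+\gamma_n$. Either it has distance at least $m^{-4}$ from zero, or it is a vanishing sum of three terms whose indices are at bounded cyclic distance.*

*Proof.* The polynomial $\pi=X^3+X+1$ is irreducible. It has one root inside the unit circle and two outside. Any root $\theta$ is a unit, so no nonzero power of $\theta$ is rational.

Let $R=\mathbb Z[X]/(X^m-1)$. Choose a uniformly random homomorphism $\chi$ from the finite additive group $R/\pi R$ to $\mathbb R/\mathbb Z$, and put $\gamma_i=\chi(X^i)$. Let $\alpha_0=1+X^n$, and let $\alpha\in R$ represent one of the $O(m^3)$ expressions in (2).

Suppose that $r\alpha+r'\alpha_0=\pi g$ with $g\in R$ and integers $|r|,|r'|\le m^{K+10}$. The coefficients of $\pi^{-1}$ in $R\otimes\mathbb R$ decay exponentially with the cyclic distance from $0$, uniformly in $m$. Since the coefficients of $g$ are integers, they vanish beyond distance $O_K(\log m)$ from the at most five exponents occurring in $\alpha$ and $\alpha_0$. Hence these exponents fall into clusters of diameter $O_K(\log m)$ such that the terms of each cluster form a Laurent polynomial vanishing at $\theta$.

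First take $(r,r')=(1,0)$. If $\alpha\in\pi R$, then $\alpha$ is a single cluster with $\theta^i+\theta^k+\theta^l=0$, where $i\le k\le l$. The root inside the unit circle bounds $k-i$, and a root outside bounds $l-k$.

Now let $\alpha\notin\pi R$. We claim that $r=r'=0$. If $r'=0\ne r$, then every cluster of $\alpha$ is divisible by $\pi$, a contradiction. So let $r'\ne0$. The clusters of $0$ and of $n$ are distinct, and each contains a term of $\alpha$. If such a cluster contains only one term of $\alpha$, then this term has exponent $0$ or $n$, respectively, and coefficient $-r'/r$. This excludes differences, and for sums it gives $r'=-r$. A third term cannot form a cluster by itself, and $\alpha\ne\alpha_0$. The only remaining possibility is an equation $\theta^k+\theta^l=1$. It is excluded by the homomorphism $\mathbb Z[\theta]\to\mathbb F_3$ with $\theta\mapsto1$. This proves the claim.

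Therefore the distribution of $(\chi(\alpha_0),\chi(\alpha))$ has vanishing Fourier coefficients at all nonzero frequencies up to $m^{K+10}$. By the Erdős–Turán–Koksma inequality [5], the probability of any box equals its area up to $O(m^{-K-10})$.

So $\chi(\alpha_0)\in[m^{-K},2m^{-K}]$ has probability $(1+o(1))m^{-K}$. The probability that, in addition, some $\chi(\alpha)$ with $\alpha\notin\pi R$ lies within $m^{-4}$ of zero is $O(m^{-K-1})$. ∎

### 3.2. Lines

For $a\in\mathbb R$ let $L_a$ be the line defined by
$$\ell_a=y-ax+a^3 .$$
The lines $L_a$ and $L_b$ meet at $(a^2+ab+b^2,\ ab(a+b))$. At this point $\ell_c$ has the value $(c-a)(c-b)(a+b+c)$.

We need one more line. The substitution $(X,Y)=(6/a,\,3+6b/a)$ takes the curve $ab(a+b)=6$ to $Y^2=X^3+9$. This elliptic curve has connected real locus. The point $(-2,1)$, whose double is $(40,-253)$, has infinite order by the Nagell–Lutz theorem. So the rational points are dense, and we can choose five of them with $1<a<b<2$.

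Clearing denominators gives a fixed integer $N\ge1000$ and five pairs of integers $N/2<a<b<N$ with
$$ab(a+b)=y_*:=\tfrac34N^3 .$$
Let $L_*$ be the line defined by $\ell_*=y-y_*$.

Represent each $\gamma_i$ in $[-\frac12,\frac12)$, choose $k_i\in\{101,102\}$, and put
$$B=\{a\in\mathbb Z:0<|a|\le N\},\qquad B_i=\{\gamma_i+k:k\in\mathbb Z,\ -101\le k\le k_i\},\qquad A=B\cup\bigcup_iB_i .$$
Our arrangement consists of the $d=|A|+1$ lines indexed by $A\cup\{*\}$. By the choice of $m$ and the $k_i$, every large $d$ occurs.

An *exact triple* is a three-element set $\{a,b,c\}\subset A$ with $a+b+c=0$, or a three-element set $\{a,b,*\}$ with $ab(a+b)=y_*$. A *near triple* is a set $\{a,b,c\}\subset A$ with $a+b+c=\eta$; it has one element in each of $B_0$, $B_n$ and $B$. A *node* is a pair of indices contained in no triple. Let $E$ be the set of all triples and nodes, and let $E_a$ be the set of triples containing $a$.

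For a triple $p$ we have
$$\sum_{a\in p}\kappa_{a,p}\,\ell_a=\beta_p ,\tag{1}$$
where $\beta_p=0$ if $p$ is exact and $\beta_p=\eta$ if $p$ is near. For $p=\{a,b,c\}\subset A$ the weights are $\kappa_{a,p}=1/((a-b)(a-c))$. For $p=\{a,b,*\}$ they are $b$, $-a$ and $a-b$.

The *center* $o_p=(x_p,y_p)$ is the point where the three summands in (1) are equal. The center $o_j$ of a node $j$ is the intersection point of its two lines.

**Lemma 5.** *The slopes of any two lines differ by $\gtrsim1$. Each pair of indices lies in exactly one element of $E$. For $e\in E$ and $c\notin e$ we have $|\ell_c(o_e)|\gtrsim1$. Each $a\in A$ lies in a bounded number of triples, and at least three of these are contained in $A$.*

*Proof.* For the lines indexed by $A$ this follows from Lemma 4 and the formulas above. It remains to locate $L_*$.

If $a\in A$ is not an integer, then $|ab(a+b)|\le103N(N+103)<y_*-1$ for all $b\in A$. If $a,b\in B$, then $ab(a+b)-y_*$ is an integer. If it vanishes, then $|a+b|>N$, since otherwise $|ab(a+b)|\le N^3/4$. In that case no third line indexed by $A$ passes close to $L_a\cap L_b$. ∎

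In particular, $1\lesssim|\kappa_{a,p}|\lesssim1$, and distinct centers have distance $\gtrsim1$.

## 4. Infinitesimal rigidity

A *variation* is a family $q=(q_a)$ of affine functions of $x$, thought of as moving $\ell_a$ to $\ell_a+q_a$. Its first-order effect on a triple $p$ is
$$\tau_p(q)=\sum_{a\in p}\kappa_{a,p}\,q_a(x_p).$$
We show that these numbers determine $q$ up to projective motions, even after the removal of a line.

### 4.1. Webs

For a vector field $\xi$, let $\xi_a(x)$ be the derivative of $\ell_a$ along $\xi$, restricted to $L_a$. It is affine for the eight-dimensional space of projective vector fields. Let $\mathfrak G$ be the ten-dimensional space spanned by these and by
$$\xi^{(7)}=(y^2-x^3)\,\partial_x-x^2y\,\partial_y,\qquad \xi^{(9)}=(3xy^2-x^4)\,\partial_x+(2y^3-x^3y)\,\partial_y .$$
Substituting $y=ax-a^3$ gives
$$\xi^{(7)}_a=2a^5x-a^7,\qquad \xi^{(9)}_a=3a^7x-2a^9 .$$
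So each $\xi\in\mathfrak G$ defines a variation of the lines $L_a$, $a\in\mathbb R$. Differentiating (1) shows that $\tau_p(\xi)=0$ for exact triples, and $\tau_p(\xi)\lesssim\eta|\xi|$ for near triples.

Put $\psi_a=3a^2-x$. For distinct $a,b,c$ with sum zero we have $\psi_a(x_p)=(a-b)(a-c)$. Hence
$$\tau_p\bigl((u_a\psi_a)_a\bigr)=u_a+u_b+u_c .\tag{2}$$

**Lemma 6.** *Let $a$ run through ten bounded real numbers at mutual distance at least one. Then $|\xi|+|u|\le C\max_a|\xi_a+u\psi_a|$ for all $\xi\in\mathfrak G$ and $u\in\mathbb R$, with $C$ bounded.*

*Proof.* By compactness it suffices to prove injectivity. The expression $\xi_a+u\psi_a$ has degree at most nine in $a$. So if it vanishes for ten values, it vanishes for all $a$. Then (2) gives $3u=0$. Now $\xi$ is tangent to all the lines $L_a$. Three of them pass through each point of an open set, so $\xi=0$. ∎

A *web* consists of three disjoint sets $W_k=\{\omega_k+i:i\in I_k\}$ whose elements have mutual distance $\gtrsim1$. Here $\omega_1+\omega_2+\omega_3=0$ and $|\omega_k|\le201$. Each $I_k$ is an interval of integers which contains $[-100,100]$ and is contained in $[-103,103]$. We allow at most three elements to be removed from the web. Its *triples* have sum zero and one element in each $W_k$.

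**Lemma 7.** *Suppose that $\tau_p(q)\lesssim\rho$ for all triples of a web. Then there are $\xi\in\mathfrak G$ and $u_1,u_2,u_3$ with sum zero such that $q_a=\xi_a+u_k\psi_a+O_*(\rho)$ for $a\in W_k$.*

*Proof.* First let $\rho=0$. By Lemma 6 the stated solutions form a space of dimension twelve, so we must bound the dimension of all solutions by twelve. Note that $q_a$ is determined by two triples containing $a$ once their other members are known.

Among the index triples $(i,i,-2i)$ with $i\in\{0,11,22,33\}$, one has no removed element within distance five in any of the three sets. Take it as the origin of the indices.

Start with the nine lines of index $0$ or $\pm1$, and the line of index $2$ in $W_1$. They contain eight triples: $(0,0,0)$, the six permutations of $(1,0,-1)$, and $(2,-1,-1)$. List the lines of index $0$ first and the line of index $2$ last. Then each line is the last member of at most two of these triples. So the eight equations are independent, and they leave $20-8=12$ parameters.

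Further lines are now determined in the following order.

| set | index | triples used |
|---|---|---|
| $W_3$ | $-2$ | $(1,1,-2),\ (2,0,-2)$ |
| $W_2$ | $-2$ | $(1,-2,1),\ (2,-2,0)$ |
| $W_2$ | $2$ | $(-1,2,-1),\ (0,2,-2)$ |
| $W_3$ | $2$ | $(-1,-1,2),\ (0,-2,2)$ |
| $W_1$ | $-2$ | $(-2,1,1),\ (-2,2,0)$ |

Suppose that all lines with index in $[-r,r]$ are determined, and consider a line of index $\pm(r+1)$. For $2\le r\le4$ it lies in $r$ triples with two known lines. For $r\ge5$ it lies in at least five triples of the full web whose other indices are in $[-r,r]$; the ends of the intervals do not interfere, since the origin was moved by at most $66$. Each removed element spoils at most one of these triples. So all lines are determined.

For general $\rho$, note that there are finitely many choices of the $I_k$ and of the removed indices. For each choice, the matrix of $\tau$ depends rationally on $(\omega_1,\omega_2)$. It has constant rank as long as the elements of the web are distinct. By the Łojasiewicz inequality [1, §2.6], its least nonzero singular value is bounded below by a constant times a fixed power of their minimal distance. Hence it is $\gtrsim1$. ∎

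### 4.2. The whole arrangement

**Proposition 8.** *Let $D\subset A$ with $|D|\le2$, let $q$ be a variation, and let $\lambda\in\mathbb R$. Suppose that $\tau_p(q)\lesssim\rho$ for the exact triples in $A\setminus D$, and that $\tau_p(q)+\lambda\lesssim\rho$ for the near triples in $A\setminus D$. Put $\rho'=\rho+\eta|q|$.*

1. *We have $\lambda\lesssim\rho'$, and there is $\xi\in\mathfrak G$ with $q_a-\xi_a\lesssim\rho'$ for all $a\in A\setminus D$.*
2. *Suppose further that $|D|\le1$, and that $\tau_p(q)\lesssim\rho$ for the triples which contain $*$ and avoid $D$. Then $\xi$ can be chosen projective, and the estimate also holds for $a=*$.*

*Proof.* We omit the elements of $D$ throughout.

For each $i$, the sets $B_i,B_{i+1},B_{i+3}$ form a web, and consecutive webs share one set. Apply Lemma 7 to each web and compare the results by Lemma 6. The errors add up over at most $m$ steps. We obtain a single $\xi\in\mathfrak G$ and numbers $u_i$ with
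$$q_a=\xi_a+u_i\psi_a+O_*(\rho)\quad(a\in B_i),\qquad u_i+u_{i+1}+u_{i+3}\lesssim\rho .$$
As $X^3+X+1$ has no root on the unit circle, this circulant system has a bounded inverse. So $u_i\lesssim\rho$.

Next apply Lemma 7 to the web in $B$ with centers $-201,0,201$ and $I_k=[-100,100]$. A triple inside the middle set shows $u_2\lesssim\rho$. Triples with two elements in the middle set then show $u_1,u_3\lesssim\rho$. The other lines of $B$ are determined in order of increasing $|a|$. So $q_a=\xi'_a+O_*(\rho)$ on $B$, for some $\xi'\in\mathfrak G$.

The sets $B_0-\eta$, $B_n$ and $B\cap[-100,100]$ also form a web. Add $\lambda\psi_a$ to $q_a$ for $a\in B_0$. By (2), the new variation has $\tau_p\lesssim\rho'$ on this web. Lemmas 7 and 6 now give $\xi-\xi'\lesssim\rho'$ and $(u_1,u_2,u_3)=(\lambda,0,0)+O_*(\rho')$. Since $u_1+u_2+u_3=0$, this proves (1).

For (2), let $c_7$ and $c_9$ be the coefficients of $\xi^{(7)}$ and $\xi^{(9)}$ in $\xi$. Then
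$$q_*(x)-\xi_*(x)=y_*(c_7x^2+c_9x^3)+\text{an affine function of }x .$$
At least four triples $p$ contain $*$ and avoid $D$. At the corresponding four points $x_p$, this cubic is $\lesssim\rho'$. Hence so are all its coefficients. ∎

## 5. Stresses

We now add a smoothing parameter $\varepsilon_j$ for each node $j$. Define $T(\varepsilon,q)\in\mathbb R^E$ by
$$T_j=\varepsilon_j\ \text{ for nodes},\qquad T_p=\tau_p(q)+\sum_{a\in p}\kappa_{a,p}\sum_{\text{nodes }j=\{a,b\}}\frac{\varepsilon_j}{\ell_b(o_p)}\ \text{ for triples}.$$
Extend $\beta$ by zero on the nodes. Let $H$ be the space of pairs $(\varepsilon,q)$ with $q_1=q_2=q_3=q_4=0$, and put $\Lambda=T(H)$. A *stress* is an element of $\Lambda^\perp$.

The lines $L_1,\dots,L_4$ are in general position. So any pair can be moved into $H$ by subtracting a projective vector field of size $\lesssim|q|$. Thus, for all $(\varepsilon,q)$,
$$\operatorname{dist}(T(\varepsilon,q),\Lambda)\lesssim\eta|q| .\tag{3}$$

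Let $\mathbf 1_j$ be the unit vector of a node $j$. For a function $\varphi$ on $E_a$, let $z_a(\varphi)\in\mathbb R^E$ have the entries $\kappa_{a,p}\varphi(p)$ on $E_a$, and zero elsewhere.

**Lemma 9.** *The following estimates hold.*

1. *$|(\varepsilon,q)|\lesssim|T(\varepsilon,q)|$ for $(\varepsilon,q)\in H$.*
2. *$\operatorname{dist}(\beta,\Lambda)\gtrsim\eta$.*
3. *Let $a\in A$. If $|\varphi|\lesssim1$ and $\varphi$ has distance $\gtrsim1$ from the affine functions of $x_p$, then $\operatorname{dist}(z_a(\varphi),\Lambda)\gtrsim1$.*
4. *$\operatorname{dist}(\mathbf 1_j,\Lambda)\gtrsim1$ for every node $j$.*

*Proof.* (1) With $\rho=|T(\varepsilon,q)|$ we have $\varepsilon\lesssim\rho$ and $\tau(q)\lesssim\rho$. By Proposition 8(2), $q$ is within $O_*(\rho')$ of a projective field. That field is itself $\lesssim\rho'$, because $q_1=\dots=q_4=0$. So $|q|\lesssim\rho+\eta|q|$, and the last term can be absorbed.

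In the other parts, let $\rho$ be the distance in question and let $(\varepsilon,q)\in H$ attain it.

(2) We have $\varepsilon\lesssim\rho$, and $q\lesssim\eta$ by (1). Proposition 8 with $\lambda=-\eta$ gives $\eta\lesssim\rho+\eta^2$.

(3) We have $\varepsilon\lesssim\rho$ and $q\lesssim1$. Apply Proposition 8(2) with $D=\{a\}$. It gives $\varphi(p)=(q_a-\xi_a)(x_p)+O_*(\rho+\eta)$ for $p\in E_a$. Hence $\rho\gtrsim1$.

(4) Write $j=\{a,b\}$ with $a\in A$. We have $q\lesssim1$ and $\varepsilon_j-1\lesssim\rho$, and the other entries of $\varepsilon$ are $\lesssim\rho$. Apply Proposition 8(1) with $D=j\cap A$. For the triples $p\subset A$ containing $a$ it gives
$$(q_a-\xi_a)(x_p)+1/\ell_b(o_p)\lesssim\rho+\eta .$$
By Lemma 5 there are three such triples, and the second divided difference of $1/\ell_b$ at their centers has absolute value $\gtrsim1$. Hence $\rho\gtrsim1$. ∎

Let $Q$ be the orthogonal projection onto $\Lambda^\perp$. Let $\Gamma$ be the graph on $E$ in which $e$ and $f$ are adjacent if $|Q_{ef}|\ge m^{-C_0}$.

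**Lemma 10.** *For a suitable constant $C_0$, independent of $K$, the graph $\Gamma$ is connected and has bounded diameter.*

*Proof.* Suppose that $z=z'+z''$ with disjoint supports, where $|z|\lesssim1$, $\operatorname{dist}(z,\Lambda)\lesssim\eta$ and $\operatorname{dist}(z',\Lambda)\gtrsim1$. Then
$$\langle z',Qz''\rangle=-|Qz'|^2+O_*(\eta).$$
So an edge of $\Gamma$ joins the two supports. We use this observation three times.

First let $a\in A$, and split $E_a$ into two nonempty parts $S$ and $S'$. The vector $z_a(1)$ is the image of the variation with $q_a=1$ and all other entries zero, so (3) applies to it. Since $|E_a|\ge3$, the indicator function of $S$ has distance $\gtrsim1$ from the affine functions. By Lemma 9(3), an edge joins $S$ and $S'$. So $E_a$ is connected in $\Gamma$, and its size is bounded.

Next let $j=\{a,b\}$ be a node. The vector
$$\mathbf 1_j+z_a(1/\ell_b)+z_b(1/\ell_a)$$
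lies in $\Lambda$, and its three summands have disjoint supports. By Lemma 9(4), the node $j$ is adjacent to a triple.

Finally, suppose that $a,b\in A$ in the last display. By Lemma 9(3), there are edges from $E_a$ to $\{j\}\cup E_b$ and from $E_b$ to $\{j\}\cup E_a$. So $E_a$ and $E_b$ have distance at most two. If $\{a,b\}$ is not a node, then $E_a$ and $E_b$ intersect. Every triple lies in some $E_a$ with $a\in A$, so the lemma follows. ∎

**Proposition 11.** *There are $t\in\beta+\Lambda$ and a stress $\mu$ such that, for all $e\in E$,*
$$t_e\mu_e>0,\qquad \eta\lesssim|t_e|\lesssim\eta,\qquad \eta\lesssim|\mu_e|\lesssim\eta .$$

*Proof.* Start with $t=\mu=Q\beta$. By Lemma 9(2), some $e_0$ has $|t_{e_0}|\gtrsim\eta$. Let $S_k$ be the ball of radius $k$ around $e_0$ in $\Gamma$. We maintain the following property: on $S_k$ the entries $t_e$ and $\mu_e$ have the same sign and absolute values at least $\delta_k\gtrsim\eta$, while outside $S_k$ they are equal.

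For the inductive step put $r=\delta_k/(4|E|)$. Let $v$ be supported on $S_k$, with independent entries uniformly distributed in $[-r,r]$. Replace $\mu$ by $\mu+Qv$, and $t$ by $t+Qv-v$. This preserves $\mu\in\Lambda^\perp$, $t\in\beta+\Lambda$, and the equality outside $S_k$. No entry changes by more than $\delta_k/4$.

Put $\delta_{k+1}=rm^{-C_0}/(2|E|)$. Each $f\in S_{k+1}\setminus S_k$ has a neighbor in $S_k$. So the new $|\mu_f|$ is less than $\delta_{k+1}$ with probability at most $1/(2|E|)$. Hence some $v$ works for all these $f$. By Lemma 10, we reach $S_k=E$ after a bounded number of steps. ∎

From now on $\sigma_e$ denotes the common sign of $t_e$ and $\mu_e$.

## 6. Smoothing the arrangement

### 6.1. Nearby curves

Let $F$ be the product of all $d$ functions $\ell_a$. For $e\in E$ put $U_e=F/\prod_{a\in e}\ell_a$. We identify polynomials of degree at most $d$ with ternary forms of degree $d$, and use the norm
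$$\|h\|=\sup_{0\ne w\in\mathbb C^3}\frac{|h(w)|}{\prod_a(|\ell_a(w)|+\delta|w|)} .$$
Here $\delta=m^{-C_1}$. The constant $C_1$ is independent of $K$, and so large that $|\ell_a(w)|\ge d\delta|w|$ wherever Lemma 5 is used below to keep $w$ away from $L_a$. Dropping $\delta|w|$ from all such factors changes the denominator by a factor of less than three. The norm has the following properties.

- **(N1)** The polynomials $F/\ell_a$ and $U_e$, and their products with $x$ or $y$, have norm $\lesssim1$. Moreover, $\frac13\le\|F\|\le1$.
- **(N2)** On a complex ball of radius $\gtrsim1$ around $o_e$, the function $h/U_e$ and its derivatives up to order three are $\lesssim\|h\|$.
- **(N3)** An element $\xi\in\mathfrak{gl}_3(\mathbb R)$ acts on forms with operator norm $\lesssim|\xi|$.

The first is immediate, and the second follows from Cauchy's estimates. So does the third, since the denominator changes by a bounded factor when a unit vector $w$ moves by at most $\delta/d$.

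Put
$$h(\varepsilon,q)=\sum_j\varepsilon_jU_j+\sum_aq_aF/\ell_a .$$

**Lemma 12.** *Every real polynomial $h$ of degree at most $d$ can be written as*
$$h=h(\varepsilon,q)+\xi F+\sum_{\text{triples }p}\alpha_pU_p ,$$
*where $(\varepsilon,q)\in H$, $\xi\in\mathfrak{gl}_3(\mathbb R)$, and the $\alpha_p$ are affine functions. All these data are $\lesssim\|h\|$. Moreover, $\varepsilon_j=(h/U_j)(o_j)$, and $\alpha_p$ equals the $1$-jet of $h/U_p$ at $o_p$ up to $O_*(\eta\|h\|)$.*

*Proof.* Define $\varepsilon_j$ as stated. For an exact triple, let $\alpha_p$ be the $1$-jet. For a near triple, let $\alpha_p$ interpolate $h/U_p$ at the three intersection points of its lines. These points form a triangle whose sides and heights are both $\lesssim\eta$ and $\gtrsim\eta$. So (N2) gives the asserted estimates.

Put $h_1=h-\sum\varepsilon_jU_j-\sum\alpha_pU_p$. Distinct elements of $E$ share at most one line. Hence $h_1$ vanishes at all intersection points of the lines, and to second order at the exact triples. So $h_1/(F/\ell_a)$ restricts to an affine function $q_a$ on $L_a$. Evaluating at two points of $L_a$ at distance $\gtrsim1$ from each other and from the other lines gives $q_a\lesssim\|h\|$.

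Now $h-h(\varepsilon,q)-\sum\alpha_pU_p$ vanishes on all the lines, so it equals $cF$ with $c\lesssim\|h\|$. Finally, choose $\xi$ to absorb $c$ and $q_1,\dots,q_4$. ∎

Let $\|h\|\le\eta^{1/3}$. At a node $j=\{a,b\}$ we use the local equation
$$G_j=(F+h)/U_j=\ell_a\ell_b+h/U_j .$$
It has a unique critical point near $o_j$, with critical value $\varepsilon_j+O_*(\|h\|^2)$.

At a triple $p$ we use the three functions $\kappa_{a,p}\ell_a-\beta_p/3$ as coordinates $z=(z_1,z_2,z_3)$ on the Euclidean plane $z_1+z_2+z_3=0$. Let $\kappa_p$ be the product of the three weights. The local equation is
$$G_p=\kappa_p(F+h)/U_p=z_1z_2z_3+g_p,\qquad g_p=-\frac{\beta_p}6|z|^2+\frac{\beta_p^3}{27}+\kappa_p\frac h{U_p}.$$
On this plane $z_1z_2z_3$ is harmonic, and the Laplacian of $z_iz_k$ is $-\frac23$ for $i\ne k$. At $z=0$ the three functions $\ell_a$ with $a\in p$ are $\lesssim\eta$. Inserting the decomposition of Lemma 12 therefore gives
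$$\Delta g_p(0)=-\tfrac23\bigl(\beta_p+T_p(\varepsilon,q)\bigr)+O_*\bigl(\eta\|h\|+|\alpha|\bigr).\tag{4}$$
The term $\xi F$ contributes only to the error, because $\tau_p(\xi)\lesssim\eta|\xi|$.

**Lemma 13.** *If $\|h\|\le\eta^{1/3}$, then the curve $F+h=0$ has only simple singularities.*

*Proof.* On the complex ball around a center, the gradient of $G_e$ is a negligible perturbation of the gradient of $\ell_a\ell_b$ or of $z_1z_2z_3$. So it has one or four zeros, counted with multiplicity. Every other point of $\mathbb{CP}^2$ has a neighborhood of radius $\gtrsim1$ which stays away from all lines but at most one. There the equation is a negligible $C^1$-perturbation of a linear or constant function, so the curve is nonsingular. Thus all singular points are isolated with Milnor number at most four, and hence simple. ∎

### 6.2. Marked curves

For each triple fix a real disc $D_p$ around $z=0$, of radius $\gtrsim1$, on which (N2) applies. Let $F+h$ define a smooth real curve, with $\|h\|<\eta^{1/3}$. We call it *marked* if

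- for each node $j$, the critical value of $G_j$ has the sign $\sigma_j$, and
- for each triple $p$, the set $\{\sigma_pG_p>0\}\cap D_p$ has a component disjoint from $\partial D_p$.

Being marked is preserved along paths of smooth curves with $\|h\|<\eta^{1/3}$. Indeed, the critical values cannot vanish, and the curves remain transversal to the circles $\partial D_p$.

**Proposition 14.** *There is a marked curve with $\|h\|\lesssim\eta$.*

*Proof.* Choose $(\varepsilon,q)\in H$ with $\beta+T(\varepsilon,q)=t$, and start with $h=h(\varepsilon,q)$. By Lemma 9(1) we have $\|h\|\lesssim\eta$.

The Hessian of $z_1z_2z_3$ is a linear isomorphism from the plane to the traceless symmetric matrices. By (4), there is thus a point $z^p\lesssim\eta$ where the Hessian of $G_p$ equals $-\frac13t_p\,\mathrm{Id}+O_*(\eta^2)$. Since $h/U_p$ is a combination of the products $\ell_a\ell_b$ with $a,b\in p$ and coefficients $\lesssim\eta$, the value and the gradient of $G_p$ at $z^p$ are $\lesssim\eta^2$.

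We add a correction $\sum\alpha_pU_p$, with affine $\alpha_p$, so that $G_p(z^p)=t_p^3/100$ and $\nabla G_p(z^p)=0$ for all $p$. For $p'\ne p$, the quotient $U_{p'}/U_p$ is divisible by two of the $\ell_a$ with $a\in p$, so its $1$-jet at $z^p$ is $\lesssim\eta$. Hence the linear system for the $\alpha_p$ is a negligible perturbation of a block diagonal one, whose blocks have inverses $\lesssim1$. It has a solution $\alpha\lesssim\eta^2$.

After the correction we have, for $|\zeta|\le1$,
$$G_p(z^p+t_p\zeta)=t_p^3\left(\zeta_1\zeta_2\zeta_3-\tfrac16|\zeta|^2+\tfrac1{100}\right)+O_*(\eta^4).$$
The bracket is positive at $\zeta=0$. It is negative for $|\zeta|=\frac12$, because $|\zeta_1\zeta_2\zeta_3|\le|\zeta|^3/(3\sqrt6)$. Since $|t_p|\gtrsim\eta$, the required component exists.

At a node $j$, the critical value is $t_j+O_*(\eta^2)$, which has the sign $\sigma_j$. These are strict inequalities, so they survive a sufficiently small perturbation which makes the curve smooth. ∎

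**Proposition 15.** *Every marked curve with $\|h\|\le\sqrt\eta$ is projectively equivalent to a marked curve $F+h'$ with $\|h'\|\lesssim\eta$.*

*Proof.* Put $s=\|h\|+\eta$, so that $s^2\le4\eta$. Decompose $h$ as in Lemma 12.

Fix a triple $p$. The function $g_p$ and its derivatives up to order three are $\lesssim s$ on $D_p$. On the component given by the marking, $\sigma_pG_p$ has a positive maximum at some point $z^0$. The Hessian there is negative semidefinite. The Hessian of $z_1z_2z_3$ has eigenvalues $\pm c|z|$ with a constant $c>0$. Hence $z^0\lesssim s$.

The conditions on the gradient, the Laplacian and the value at $z^0$ now give
$$\nabla g_p(0)\lesssim s^2,\qquad \sigma_p\Delta g_p(0)\le O_*(s^2),\qquad \sigma_pg_p(0)\ge-O_*(s^3).\tag{5}$$

We also have $\sigma_pg_p(0)\le O_*(s^3)$. To see this, follow the segment from $z^0$ to $0$, and then a ray to $\partial D_p$ on which $\sigma_pz_1z_2z_3=|z|^3/(3\sqrt6)$. On the segment, $\sigma_pG_p=\sigma_pg_p(0)+O_*(s^3)$. On the ray,
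$$\sigma_pG_p\ \ge\ \sigma_pg_p(0)+\frac{|z|^3}{3\sqrt6}-O_*(s^2|z|+s|z|^2)\ \ge\ \sigma_pg_p(0)-O_*(s^3).$$
The component of $z^0$ does not reach $\partial D_p$, so $\sigma_pG_p$ is not positive along the whole path. This gives the bound.

Thus the $1$-jet of $g_p$ at $0$ is $\lesssim s^2$, and $\alpha_p\lesssim\eta$ for all $p$. Put $t'=\beta+T(\varepsilon,q)$. By (4), (5) and the marking at the nodes,
$$\sigma_et'_e\ge-O_*(\eta)\qquad\text{for all }e\in E .$$
On the other hand, $\mu$ is a stress, so
$$\sum_{e\in E}|\mu_e|\,\sigma_et'_e=\langle\mu,\beta\rangle\lesssim\eta^2 .$$
By Proposition 11 we have $\eta\lesssim|\mu_e|\lesssim\eta$ for every $e$. Hence $t'\lesssim\eta$, and Lemma 9(1) gives $(\varepsilon,q)\lesssim\eta$.

We have shown that $\|h-\xi F\|\lesssim\eta$, where $\xi\lesssim s$. By (N3),
$$\exp(-\xi)(F+h)=F+h'\qquad\text{with }\|h'\|\lesssim\eta+s^2\lesssim\eta .$$
The path $\exp(-r\xi)(F+h)$, for $0\le r\le1$, consists of smooth curves at distance $\lesssim\sqrt\eta$ from $F$. So $F+h'$ is marked. ∎

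### 6.3. Proof of the main results

**Theorem 16.** *For every sufficiently large $d$ there is a bounded rigid isotopy class of smooth real plane curves of degree $d$.*

*Proof.* Let $\mathcal K$ be the set of real curves $F+h$ with $\|h\|\le\frac12\sqrt\eta$. It is compact, and its members have only simple singularities by Lemma 13.

Let $\mathcal U$ be the union of the $G$-orbits of the marked curves with $\|h\|<\sqrt\eta$. This set is open, and it is nonempty by Proposition 14. By Proposition 15, every curve in $\mathcal U$ is equivalent to a marked curve in $\mathcal K$.

We show that $\mathcal U$ is closed in the space of smooth curves. Let $g_iC_i$ converge to a smooth curve $C$, where $g_i\in G$ and the $C_i\in\mathcal K$ are marked. After passing to a subsequence, the polynomials defining the $C_i$ converge and define a curve $C_\infty\in\mathcal K$. Both $C$ and $C_\infty$ are stable. By properness, a subsequence of the $g_i$ converges to some $g\in G$ with $gC_\infty=C$. So $C_\infty$ is smooth. Being marked is a locally constant property of smooth curves near $F$. Hence $C_\infty$ is marked, and $C\in\mathcal U$.

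Thus $\mathcal U$ is a nonempty union of rigid isotopy classes, and it is contained in $G\cdot\mathcal K$. ∎

**Corollary 17.** *For every sufficiently large $d$ there is a smooth real plane curve $C$ of degree $d$ with the following property. Every patchwork which is rigidly isotopic to $C$ has a cell containing $\operatorname{conv}\{(3,3),(d-6,3),(3,d-6)\}$.*

*Proof.* Combine Theorem 16 with Proposition 2. ∎

## 7. Concluding remarks

By Lemma 1, the obstruction is not tied to toric degenerations. The closure of a bounded class contains no semistable curve with a multiple component or a non-simple singular point. So such a class cannot be reached by a small perturbation of a multiple smooth conic either.

Our degrees are very large, and the signs $\sigma_e$ are dictated by a stress, which leaves little control over the real scheme.

**Question 18.** What is the least degree of a bounded rigid isotopy class? Is there a bounded class of $M$-curves?

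A real scheme may split into several rigid isotopy classes. The real scheme of a bounded class might therefore still be realized by a patchwork in another class.

**Question 19.** Is there a real scheme of degree $d$ all of whose rigid isotopy classes are bounded?

Finally, Viro's method works in every dimension [21]. Our proof uses the plane in two ways: through the ovals near a triple point, and through the explicit smoothing of nodes that goes back to Brusotti [2].

**Question 20.** Are there bounded rigid isotopy classes of hypersurfaces in $\mathbb{RP}^n$ for $n\ge3$?
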